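# The inequalities $0<h_*<\sqrt{2u_*}<\infty$ hold on $\mathbb Z^d$, $d\ge3$, and on every transient transitive graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h_*$ be the critical level for level-set percolation of the discrete Gaussian free field, and $u_*$ the critical intensity for the vacant set of random interlacements. Sznitman proved $0<h_*<\sqrt{2u_*}$ on regular trees. He asked whether this holds on $\mathbb Z^d$, and how general it is. We prove that on every transient graph of bounded degree, $h_*\ge c$ and $u_*\ge \frac12h_*^2+c$, where $c>0$ depends only on the maximal degree. We also prove $u_*<\infty$ under a weak lower bound on capacities. Consequently, on every transient quasi-transitive graph both models have a non-trivial phase transition, the sign clusters of the free field percolate, and $h_*<\sqrt{2u_*}$.

## 1. Introduction

### 1.1 Setting

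Throughout, $G$ is an infinite connected graph with vertex set $V$ and symmetric conductances satisfying, for some integer $\Delta\ge2$,

$$c_{xy}\ge 1\quad (x\sim y),\qquad \lambda_x:=\sum_{y\sim x}c_{xy}\le\Delta\quad (x\in V).\tag{1.1}$$

The main case is a graph of maximal degree $\Delta$ with unit conductances. After scaling, (1.1) covers all uniformly elliptic conductances on graphs of bounded degree.

We assume that the random walk $(X_k)$ with transition probabilities $p_{xy}=c_{xy}/\lambda_x$ is transient. Its Green function is $g(x,y)=\lambda_y^{-1}\sum_{k\ge0} P_x(X_k=y)$. For finite $K\subset V$, the equilibrium measure and the capacity are

$$e_K(x)=\lambda_xP_x(X_k\notin K\text{ for all }k\ge1)\,1_K(x),\qquad \operatorname{cap}(K)=\sum_xe_K(x).$$

The Gaussian free field $\varphi$ is the centered Gaussian field with covariance $g$. The vacant set $\mathcal V^u$ of random interlacements is characterized by $\mathbb P(K\subset\mathcal V^u)=e^{-u\operatorname{cap}(K)}$. Say that a random set *percolates* if it has an infinite component with positive probability, and put

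$$h_*=\sup\{h:\{\varphi\ge h\}\text{ percolates}\},\qquad u_*=\sup\{u\ge0:\mathcal V^u\text{ percolates}\}.$$

### 1.2 Previous results

**On $\mathbb Z^d$, $d\ge3$.** The bounds $0\le h_*<\infty$ are due to Bricmont, Lebowitz and Maes [BLM] and to Rodriguez and Sznitman [RS]. The bounds $0<u_*<\infty$ are due to Sznitman [Sz10] and to Sidoravicius and Sznitman [SS]. Lupu [Lu] proved $h_*\le\sqrt{2u_*}$. Drewitz, Prévost and Rodriguez [DPR1] proved $h_*>0$.

**The strict inequality.** Sznitman [Sz16] proved $0<h_*<\sqrt{2u_*}$ on regular trees and raised the question for $\mathbb Z^d$ and for general graphs. Abächerli and Sznitman [AS] extended the result to large classes of trees. The case of $\mathbb Z^d$ is stated as open in [AS]; see also [Sz19]. To my knowledge, the strict inequality has been known only on trees.

**Other graphs.** The inequality $h_*\ge0$ holds on all transient graphs [AS]. Strict positivity and finiteness of the thresholds have required geometric assumptions.

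- Teixeira [Te] treated $u_*$ on certain families of graphs, Sznitman [Sz12] on certain products $G'\times\mathbb Z$, and Teixeira and Tykesson [TT] on non-amenable Cayley graphs.
- Drewitz, Prévost and Rodriguez [DPR2] proved that both thresholds are positive and finite under two-sided polynomial bounds on volumes and on $g$, together with an isoperimetric condition. This covers transient Cayley graphs of polynomial growth. They also obtain local uniqueness, which we do not consider.
- Drewitz, Gallo and Prévost [DGP] proved $h_*>0$ on supercritical Galton–Watson trees.
- Chiarini, Liu and Nitzschner [CLN] recently proved $0\le h_*<\infty$ and $0<u_*<\infty$ on supercritical Bernoulli clusters of $\mathbb Z^d$, $d\ge3$.

### 1.3 New results

For finite $A\subset V$, let $\mathcal C^h(A)$ be the union of the components of $\{\varphi\ge h\}$ that meet $A$.

**Theorem 1 (the sign clusters always percolate).** *Let $G$ be transient and satisfy (1.1). Put $h_0=2^{-\Delta-6}\Delta^{-5/2}$. For $0\le h\le h_0$ and every finite non-empty $A\subset V$,*

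$$\mathbb E\Big[e^{4h_0^2\operatorname{cap}(A\cup\mathcal C^h(A))};\ |\mathcal C^h(A)|<\infty\Big]\le2.\tag{1.2}$$

*Moreover, $\{\varphi\ge h_0\}$ almost surely has an infinite component. In particular $h_*\ge h_0>0$.*

**Theorem 2 (Lupu's inequality is always strict).** *There is $\kappa=\kappa(\Delta)>0$ such that, on every transient $G$ satisfying (1.1),*

$$u_*\ge\tfrac12h_*^2+\kappa .$$

*In particular $u_*>0$, and $h_*<\sqrt{2u_*}$ unless both are infinite.*

**Theorem 3 (finiteness).** *Suppose in addition that for some $c,\alpha>0$ and all finite $A\subset V$,*

$$\operatorname{cap}(A)\ge c\,\big(\log(1+|A|)\big)^{1+\alpha}.\tag{1.3}$$

*Then $u_*<\infty$.*

**Corollary 4.** *On every transient, connected, locally finite, quasi-transitive graph with unit conductances, and in particular on $\mathbb Z^d$ for every $d\ge3$,*

$$0<h_*<\sqrt{2u_*}<\infty .$$

Theorems 1 and 2, with the finiteness proved in [CLN], give the same inequalities on supercritical Bernoulli clusters.

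The hypotheses cannot simply be removed. Consider the tree in which each vertex of generation $k$ has $k+3$ children. There are at most $(n+2)!$ geodesics of length $n$ from the root, and each has capacity at least $n^2/4$. So $u_*=0$ on this graph of unbounded degree. On $\mathbb Z^3$ with a half-line attached, the half-line has finite capacity, so $u_*=\infty$.

### 1.4 Method

The proof of Theorem 1 starts from the idea of [BLM] of averaging the field over the boundary of a finite cluster with respect to harmonic measure. We use it through a Cameron–Martin shift, as in [DPR3, PS]. The new point is that this average typically lies below $h$ by a fixed amount. We prove this by adding a single vertex to the cluster.

Theorem 2 is proved by an enhancement argument in the sense of Aizenman and Grimmett [AG]. The obstacle is that the enhancement has little effect where $|\varphi|$ is large, and pivotal vertices might lie mostly in such places. We prove that they do not. A maximum principle controls negative values. Positive values are controlled by the Ray–Knight theorem and the observation that a connection uses at most two excursions from a given vertex.

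Theorem 3 uses a dyadic selection of points on a path, in the spirit of Ráth [Ra], with level sets of Green potentials in place of boxes.

## 2. Standard tools

We write $a^\pm=\max(\pm a,0)$, and $N(S)$ for the set of vertices with a neighbor in $S$. Given a vertex $o$, let $B_n$ and $\Sigma_n$ be the ball and the sphere of radius $n$ around $o$. Let $H_K$ be the entrance time of the walk in $K$. By (1.1), degrees are at most $\Delta$, and $p_{xy}\ge1/\Delta$ for $x\sim y$.

For finite non-empty $K\subset K'$ we use the classical relations

$$\sum_yg(x,y)e_K(y)=P_x(H_K<\infty),\tag{2.1}$$

$$e_K(x)=\sum_ze_{K'}(z)\,P_z(H_K<\infty,\ X_{H_K}=x),\tag{2.2}$$

$$\operatorname{cap}(K)\ge |K|^2\Big/\sum_{x,y\in K}g(x,y).\tag{2.3}$$

We also use the Markov property. Given $\varphi|_K$, the field outside $K$ is Gaussian with mean $z\mapsto E_z[\varphi_{X_{H_K}};H_K<\infty]$. Its covariance is the Green function of the walk killed on $K$, which is non-negative.

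**Cable fields.** Let $\Gamma$ be a finite connected network, and replace each edge $xy$ by a segment of length $1/c_{xy}$. The *cable field* with prescribed values on a non-empty set of vertices is defined as follows. The remaining vertex values have density proportional to $\exp(-\frac12\sum_{\{x,y\}}c_{xy}(\varphi_x-\varphi_y)^2)$. They are interpolated by conditionally independent standard Brownian bridges. Thus, given the vertex values, the maxima $m_{xy}$ of the field over the closed edges are independent, and

$$\mathbb P(m_{xy}\ge r\mid\text{vertex values})=\exp\big(-2c_{xy}(r-\varphi_x)^+(r-\varphi_y)^+\big).\tag{2.4}$$

We need one isomorphism theorem, the signed second Ray–Knight theorem. It goes back to Lupu [Lu] and is the finite-volume form of the coupling in [Sz16, Section 2]. The version below is [ALS, Proposition 2.4].

**Theorem A.** *Let $z$ be a vertex of $\Gamma$ and $O$ a possibly empty set of other vertices. Let $\psi$ be the cable field vanishing on $O\cup\{z\}$. Let $\mathbf n$ be the measure on excursions of the cable Brownian motion from $z$ to $z$ that avoid $O$. For $t>0$, let $\ell$ be the local time field of an independent Poisson process of intensity $\frac{t^2}2\mathbf n$, extended by $\ell_z=t^2/2$. Let $\mathcal K$ be the union of $\{\ell>0\}$ and the components of $\{\psi\ne0\}$ that meet it.*

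*Then the field equal to $\sqrt{\psi^2+2\ell}$ on $\mathcal K$, and to $\psi$ elsewhere, is a cable field with values $t$ at $z$ and $0$ on $O$.*

Here $\{\ell>0\}$ is almost surely connected, and it contains $z$ and all vertices visited by the excursions. Hence $\mathcal K$ is connected. If $O=\emptyset$, the $\mathbf n$-mass of the excursions visiting a vertex set $K\not\ni z$ is the effective conductance between $z$ and $K$.

## 3. Proof of Theorem 1

Fix $A$ and $h\in[0,h_0]$, and write $\mathcal C=\mathcal C^h(A)$. Put

$$\eta=8h_0,\qquad \varepsilon=2^\Delta\sqrt\Delta\,\eta=\frac1{8\Delta^2}.$$

Call a finite, possibly empty, set $S\subset V$ *admissible* if each of its components meets $A$. For such $S$ let

$$\bar S=A\cup S\cup N(S),\qquad \partial S=\bar S\setminus S,\qquad T(S)=\operatorname{cap}(\bar S),\qquad \mu_S=e_{\bar S}/T(S).$$

The probability measure $\mu_S$ is supported on $\partial S$, and

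$$\{\mathcal C=S\}=\{\varphi\ge h\text{ on }S,\ \varphi<h\text{ on }\partial S\}.$$

Let $p_h(S)$ be the probability of this event. For $x\in\partial S$, the set $S^x=S\cup\{x\}$ is again admissible.

**Lemma 5.** *For admissible $S$ and $x\in\partial S$,*

$$\mathbb P(\mathcal C=S,\ \varphi_x\ge h-\eta)\le\varepsilon\,\big(p_h(S)+p_h(S^x)\big),\tag{3.1}$$

$$\mu_S(x)\le\Delta\sum_{z\sim x}\mu_{S^x}(z).\tag{3.2}$$

*Proof.* Let $Z=\overline{S^x}\setminus\bar S$. This is the set of neighbors of $x$ outside $\bar S$. Consider the event

$$\mathcal E=\{\varphi\ge h\text{ on }S,\ \ \varphi<h\text{ on }(\partial S\setminus\{x\})\cup Z\}.$$

It does not involve $\varphi_x$. On $\mathcal E$, the set $\mathcal C$ equals $S$ or $S^x$, so $\mathbb P(\mathcal E)\le p_h(S)+p_h(S^x)$. Given the other values in $\overline{S^x}$, the variable $\varphi_x$ is Gaussian with variance $1/\lambda_x\ge1/\Delta$. Hence

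$$\mathbb P(\mathcal E,\ h-\eta\le\varphi_x<h)\le\sqrt\Delta\,\eta\,\big(p_h(S)+p_h(S^x)\big).$$

Now condition on $\varphi|_{\bar S}$, on the event $\{\mathcal C=S\}$. A walk started outside $\bar S$ can enter $\bar S$ only through $\partial S$, where $\varphi<h$. Since $h\ge0$, the variables $(\varphi_z)_{z\in Z}$ have conditional means at most $h$. Their conditional covariances are non-negative. By Slepian's inequality, they are all below $h$ with conditional probability at least $2^{-|Z|}\ge2^{-\Delta}$. Therefore

$$\mathbb P(\mathcal C=S,\ \varphi_x\ge h-\eta)\le2^\Delta\,\mathbb P(\mathcal E,\ h-\eta\le\varphi_x<h),$$

which proves (3.1).

Next apply (2.2) with $K=\bar S$ and $K'=\overline{S^x}$. All neighbors of $x$ lie in $K'$, so $e_{K'}(x)=0$. Thus only $z\in Z$ contribute to $e_K(x)$, and $e_K(x)\le\sum_{z\sim x}e_{K'}(z)$. Summing (2.2) over the entrance point gives

$$T(S)=\sum_ze_{K'}(z)P_z(H_K<\infty)\ge T(S^x)/\Delta.$$

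These two bounds give (3.2). ∎

Call $S$ *good* if

$$\sum_x\mu_S(x)\,\mathbb P(\varphi_x\ge h-\eta\mid\mathcal C=S)\le\tfrac12,$$

and *bad* otherwise.

**Good sets.** Let $M=\sum_xe_{\bar S}(x)\varphi_x$. By (2.1), $M$ has variance $T(S)$, and it has covariance $1$ with $\varphi_y$ for each $y\in\bar S$. The Cameron–Martin formula gives

$$p_{h+t}(S)=\mathbb E\big[e^{-tM-t^2T(S)/2};\ \mathcal C=S\big].$$

If $S$ is good, then

$$\mathbb E[M\mid\mathcal C=S]\le(h-\eta/2)T(S)\le-3h_0T(S).$$

Take $t=2h_0$. Jensen's inequality gives $p_{h+t}(S)\ge e^{4h_0^2T(S)}p_h(S)$. Since $\sum_Sp_{h+t}(S)\le1$, we obtain

$$\sum_{S\text{ good}}e^{4h_0^2T(S)}p_h(S)\le1.\tag{3.3}$$

**Bad sets.** If $S$ is bad, then (3.1) gives

$$\tfrac12p_h(S)\le\varepsilon p_h(S)+\varepsilon\sum_{x\in\partial S}\mu_S(x)p_h(S^x).$$

Using $\varepsilon\le1/4$ and (3.2),

$$p_h(S)\le4\varepsilon\Delta\sum_{x\in\partial S}p_h(S^x)\sum_{z\sim x}\mu_{S^x}(z).\tag{3.4}$$

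For $R>0$, let $F(S)=\min(R,e^{4h_0^2T(S)})$ and $Y=\sum_SF(S)p_h(S)\le R$. Multiply (3.4) by $F(S)$, use $F(S)\le F(S^x)$, and sum over bad $S$. The map $(S,x)\mapsto(S^x,x)$ is injective, and $\sum_{x\in V}\sum_{z\sim x}\mu_{S'}(z)\le\Delta$ for every admissible $S'$. Hence

$$\sum_{S\text{ bad}}F(S)p_h(S)\le4\varepsilon\Delta^2\,Y=Y/2 .$$

With (3.3), this gives $Y\le1+Y/2$, so $Y\le2$. Letting $R\to\infty$ proves (1.2).

**Percolation.** By (1.2),

$$\mathbb P(\{\varphi\ge h_0\}\text{ has no infinite component})\le2e^{-4h_0^2\operatorname{cap}(B_n)}.$$

It remains to check that $\operatorname{cap}(B_n)\to\infty$. The variable $\sum_xe_{B_n}(x)\varphi_x$ depends only on $\varphi|_{\Sigma_n}$. It has variance $\operatorname{cap}(B_n)$ and covariance $1$ with $\varphi_o$. By the Cauchy–Schwarz inequality,

$$1\le\operatorname{cap}(B_n)\operatorname{Var}\big(\mathbb E[\varphi_o\mid\varphi|_{\Sigma_n}]\big)=\operatorname{cap}(B_n)\,\big(g(o,o)-g_n(o,o)\big),$$

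where $g_n$ is the Green function killed on $\Sigma_n$. By transience, $g_n(o,o)\uparrow g(o,o)<\infty$. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

### 4.1 An intermediate model

Fix $o\in V$, $n\ge1$ and $N\ge n+3$. Let $\Gamma$ be the finite network obtained by identifying all vertices outside $B_N$ to one vertex $\partial$, merging parallel edges and deleting loops. Until Section 4.5, $\varphi$ denotes the cable field on $\Gamma$ with $\varphi_\partial=0$.

Let $h>0$ and $s\in[0,\frac12]$. Put $\chi=\varphi-h$. Independently of the field and of each other, *mark* the vertices with probability $s$. We use the following terms.

- An edge is *wet* if $\chi<0$ on the whole closed edge.
- A vertex is *dry* if no incident edge is wet.
- A vertex $x$ is *open* if $\chi_x\ge0$, or if it is dry and marked.

Every open vertex is dry. By (2.4), given the vertex values, the edges $xy$ are wet independently with probabilities

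$$1-\exp(-2c_{xy}\chi_x^-\chi_y^-).\tag{4.1}$$

Let $\mathcal A$ be the event that a path of open vertices in $B_n$ joins $o$ to $\Sigma_n$. Write $\Theta(h,s)=\Theta_{n,N}(h,s)=\mathbb P(\mathcal A)$.

**Lemma 6.** *With the right-hand sides referring to the models on $G$,*

$$\lim_{N\to\infty}\Theta_{n,N}(h,0)=\mathbb P(o\leftrightarrow\Sigma_n\text{ in }\{\varphi\ge h\}),$$

$$\limsup_{N\to\infty}\Theta_{n,N}(h,s)\le\mathbb P(o\leftrightarrow\Sigma_n\text{ in }\mathcal V^{h^2/2}).$$

*Proof.* The first statement holds because the covariances on $B_n$ converge to $g$.

For the second, realize $-\chi$ by Theorem A with $z=\partial$, $O=\emptyset$ and $t=h$. A vertex of $B_N$ visited by an excursion is joined to $\partial$ inside $\mathcal K$, where $\chi<0$. So it is not dry. Hence the open vertices of $B_N$ lie in the set $\mathcal V_N$ of unvisited vertices.

For $K\subset B_n$ we have $\mathbb P(K\subset\mathcal V_N)=\exp(-\frac{h^2}2C_N(K))$, where $C_N(K)$ is the effective conductance between $K$ and $\partial$. As $N\to\infty$, $C_N(K)\to\operatorname{cap}(K)$. By inclusion–exclusion, $\mathcal V_N\cap B_n$ converges in law to $\mathcal V^{h^2/2}\cap B_n$. ∎

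### 4.2 The two derivatives

Let $\mathrm{Piv}_x$ be the event that $\mathcal A$ holds when $x$ is declared open and fails when $x$ is declared closed. It depends only on the states of the other vertices, and it is empty if $x\notin B_n$.

For $x\in B_n$, let $\rho_x$ be the density of $\chi_x$ at $0$, and let $\mathbb P^x$ be the conditional law given $\chi_x=0$. Define

$$J_x=\rho_x\,\mathbb P^x(\mathrm{Piv}_x),\qquad J=\sum_{x\in B_n}J_x,\qquad L_x=\sum_{y\sim x}c_{xy}|\chi_y|.$$

**Lemma 7.** *The function $\Theta$ is a polynomial in $s$ whose coefficients are locally Lipschitz in $h$. Moreover,*

$$\partial_s\Theta(h,s)\ge e^{-1}\sum_{x\in B_n}\rho_x\,\mathbb E^x\Big[\frac1{\Delta+L_x};\ \mathrm{Piv}_x\Big],\tag{4.2}$$

$$\Theta(h,s)-\Theta(h+\delta,s)\le5\delta J+o(\delta)\qquad(\delta\downarrow0).\tag{4.3}$$

*Proof.* Changing $\chi_x$ from $0$ to $-a$ multiplies the joint density of the vertex values by

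$$\exp\Big(-\tfrac12\lambda_xa^2-a\sum_yc_{xy}\chi_y\Big).\tag{4.4}$$

For $a>0$, the vertex $x$ is then dry with probability $\exp(-2a\sum_yc_{xy}\chi_y^-)$. When $x$ is dry, no edge at $x$ is wet, just as under $\mathbb P^x$. The states of the other vertices are therefore determined in the same way in both cases. Since $\chi_y+2\chi_y^-=|\chi_y|$, we obtain, for measurable $f\ge0$,

$$\mathbb E\big[f(\chi_x^-,L_x);\ \chi_x<0,\ x\text{ dry},\ \mathrm{Piv}_x\big]=\rho_x\,\mathbb E^x\Big[\int_0^\infty f(a,L_x)\,e^{-\lambda_xa^2/2-aL_x}\,da;\ \mathrm{Piv}_x\Big].\tag{4.5}$$

Russo's formula for the marks gives

$$\partial_s\Theta=\sum_x\mathbb P(\chi_x<0,\ x\text{ dry},\ \mathrm{Piv}_x).$$

Apply (4.5) with $f=1$. The integrand is at least $e^{-1}$ for $a\le1/(\Delta+L_x)$. This proves (4.2).

Given the marks, $\mathcal A$ is determined by comparing $h$ with finitely many variables: the $\varphi_x$ for $x\in B_{n+1}$, and the maxima $m_{xy}$ for edges meeting $B_n$. By (2.4), these maxima are conditionally independent given the vertex values, and $m_{xy}$ has conditional density at most $2\Delta(2|r|+|\varphi_x|+|\varphi_y|)$ at $r$.

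Thus some variable of this family lies in $[h,h+\delta)$ with probability $O(\delta)$, and two of them do so with probability $O(\delta^2)$. The constants may depend on $n$ and $N$, and they are locally uniform in $h$. This proves the regularity statement. To prove (4.3), we may assume that exactly one variable lies in $[h,h+\delta)$. Below, all events refer to level $h$.

*Case 1: the variable is $\varphi_x$.* Only $x$ can change state when the level is raised to $h+\delta$. So $x$ is pivotal if $\mathcal A$ is destroyed. By (4.4) and dominated convergence, this case contributes at most

$$\sum_{x\in B_n}\mathbb P(0\le\chi_x<\delta,\ \mathrm{Piv}_x)=\delta J+o(\delta).$$

*Case 2: the variable is $m_{xy}$.* Then $\chi_x<0$ and $\chi_y<0$. Only $x$ and $y$ can change state, and a vertex that changes is dry and marked. Put

$$\mathcal F_{x,y}=\{\chi_x<0,\ \chi_y<0,\ x\text{ dry},\ m_{xy}<h+\delta\}\cap\mathrm{Piv}_x .$$

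If $\mathcal A$ is destroyed, then either $\mathcal F_{x,y}\cup\mathcal F_{y,x}$ holds, or both vertices change state and neither is pivotal. In the second situation, erasing the mark of $y$ produces a configuration in $\mathcal F_{x,y}$. That situation therefore has probability at most $\frac s{1-s}\mathbb P(\mathcal F_{x,y})\le\mathbb P(\mathcal F_{x,y})$. So Case 2 contributes at most $2\sum_x\sum_{y\sim x}\mathbb P(\mathcal F_{x,y})$.

Condition on the vertex values, the set of wet edges and the marks. If $\chi_x,\chi_y<0$ and $xy$ is not wet, then by (2.4) the event $m_{xy}<h+\delta$ has conditional probability at most $2c_{xy}\delta(\chi_x^-+\chi_y^-+\delta)$. Hence

$$\sum_{y\sim x}\mathbb P(\mathcal F_{x,y})\le2\delta\,\mathbb E\big[\lambda_x\chi_x^-+L_x;\ \chi_x<0,\ x\text{ dry},\ \mathrm{Piv}_x\big]+O(\delta^2).$$

By (4.5), this expectation equals $J_x$, because $\int_0^\infty(\lambda a+L)e^{-\lambda a^2/2-aL}\,da=1$. So Case 2 contributes at most $4\delta J+O(\delta^2)$, and (4.3) follows. ∎

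To compare (4.2) with (4.3), we need a bound on $\mathbb E^x[L_x\mid\mathrm{Piv}_x]$ that is uniform in $x$, $n$, $N$ and $s$. The next two lemmas provide it.

### 4.3 Positive values next to a pivotal vertex

**Lemma 8.** *For $x\in B_n$ and $z\sim x$,*

$$\mathbb E^x[\chi_z^+;\ \mathrm{Piv}_x]\le5\,\mathbb P^x(\mathrm{Piv}_x).$$

*Proof.* Under $\widehat{\mathbb P}$, let $\chi$ be the cable field on $\Gamma$ with the single boundary condition $\chi_x=0$. Define marks and open vertices as before. Conditioning $\widehat{\mathbb P}$ on $\chi_\partial=-h$ gives $\mathbb P^x$. Fix an interval $I\subset(-\infty,0)$ and put

$$\mathcal E=\mathrm{Piv}_x\cap\{\chi_\partial\in I\},\qquad F(t)=\widehat{\mathbb P}(\mathcal E\mid\chi_z=t).$$

We claim that

$$F(2t)\le28\,F(t)\qquad(t>0).\tag{4.6}$$

Use Theorem A at $z$ with $O=\{x\}$. Take one field $\psi$, one set of marks, and eight Poisson processes of intensity $\frac{t^2}4\mathbf n$, all independent. For non-empty $Q\subset\{1,\dots,8\}$, let $\chi^Q$ and $\mathcal K_Q$ be the field and the set obtained from $\psi$ and the superposition of the processes indexed by $Q$. The field $\chi^Q$ has value $t$ at $z$ when $|Q|=2$, and value $2t$ when $|Q|=8$. By construction, $\mathcal K_Q=\bigcup_{i\in Q}\mathcal K_{\{i\}}$.

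Let $W_i$ be the set of vertices in $\mathcal K_{\{i\}}$. It is connected in $\Gamma$ and contains $z$.

The set $\{\chi^Q<0\}=\{\psi<0\}\setminus\mathcal K_Q$ is a union of components of $\{\psi<0\}$. So a vertex outside $\mathcal K_Q$ has the same value and the same incident wet edges for $\chi^Q$ as for $\psi$. Vertices in $\mathcal K_Q$ are open for $\chi^Q$. Writing $\omega(\cdot)$ for the set of open vertices, we get

$$\omega(\chi^Q)=\omega(\psi)\cup\bigcup_{i\in Q}W_i.\tag{4.7}$$

Suppose that $\mathcal E$ holds for $Q_0=\{1,\dots,8\}$. Since $\chi^{Q_0}_\partial<0$, the vertex $\partial$ lies in no $W_i$. Thus $\chi^Q_\partial=\psi_\partial\in I$ for every $Q$. By (4.7), no set $\omega(\chi^Q)\setminus\{x\}$ connects $o$ to $\Sigma_n$.

Take a path from $o$ to $\Sigma_n$ in $\omega(\chi^{Q_0})\cup\{x\}$. If it avoids $\bigcup_iW_i$, it lies in $\omega(\chi^Q)\cup\{x\}$ for every $Q$. Otherwise, its first and last vertices in $\bigcup_iW_i$ belong to some $W_i$ and some $W_j$. Replace the part between them by a path in $W_i\cup W_j$ through $z$, and stop the new path on its first visit to $\Sigma_n$.

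In both cases $\mathcal E$ holds for at least one of the $\binom82=28$ two-element sets $Q$. A union bound proves (4.6).

Under $\widehat{\mathbb P}$, the variable $\chi_z$ is centered Gaussian. Its variance is the effective resistance between $x$ and $z$, which is at most $1/c_{xz}\le1$. Its density $q$ therefore satisfies $q(2t)\le e^{-3t^2/2}q(t)$. By (4.6),

$$\widehat{\mathbb E}[\chi_z;\ \chi_z>4,\ \mathcal E]=\int_2^\infty4t\,F(2t)q(2t)\,dt\le\int_2^\infty112\,t\,e^{-3t^2/2}F(t)q(t)\,dt\le\widehat{\mathbb P}(\mathcal E).$$

The last step uses $112\,te^{-3t^2/2}\le224e^{-6}<1$ for $t\ge2$. Hence $\widehat{\mathbb E}[\chi_z^+;\mathcal E]\le5\,\widehat{\mathbb P}(\mathcal E)$.

Both sides of the inequality in the lemma are continuous in $h$. Indeed, they are integrals of fixed functions of at most linear growth against a non-degenerate Gaussian density whose mean is continuous in $h$. Dividing by $\widehat{\mathbb P}(\chi_\partial\in I)$ and shrinking $I$ to $-h$ proves the lemma. ∎

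### 4.4 Negative values next to a pivotal vertex

**Lemma 9.** *Let $b=2^{\Delta+1}$. For $x\in B_n$ and $z\sim x$,*

$$\mathbb E^x[\chi_z^-;\ \mathrm{Piv}_x]\le\Delta^2(h+1+3b)\,\mathbb P^x(\mathrm{Piv}_x).$$

*Proof.* Under $\mathbb P^x$ the vertex $x$ is open. Let $\mathcal S$ be its open cluster in $B_n$. The event $\mathrm{Piv}_x$ is determined by $\mathcal S$: it holds exactly when $\mathcal S$ connects $o$ to $\Sigma_n$ and $\mathcal S\setminus\{x\}$ does not. So it suffices to fix $S$ with $\mathbb P^x(\mathcal S=S)>0$ and to bound $w(z)$, where

$$w(y):=\mathbb E^x[\chi_y^-\mid\mathcal S=S]<\infty.$$

Let $U=(N(S)\cap B_n)\setminus S$. Given the vertex values and the wet edges, the probability of $\{\mathcal S=S\}$ is

$$s^{\#\{v\in S:\,\chi_v<0\}}\ 1\{\text{all vertices of }S\text{ are dry}\}\ \prod_{v\in U}1\{\chi_v<0\}\big(1-s\,1\{v\text{ dry}\}\big),\tag{4.8}$$

with $0^0=1$. Let $D$ and $D^+$ be the sets of vertices within distance $2$ and $3$ of $S$. Both lie in $B_N$.

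*Step 1: a one-site estimate.* We show that

$$w(y)\le b\quad(y\in S),\qquad w(y)\le b+\sum_vp_{yv}w(v)\quad(y\in D\setminus S).\tag{4.9}$$

We have $w(x)=0$, so let $y\in D\setminus\{x\}$. Condition on $\mathcal S=S$, on $\chi_y<0$, on all other vertex values, and on which edges not incident to $y$ are wet. (If $\chi_y<0$ has conditional probability zero, then $w(y)=0$.)

In (4.8), the power of $s$ is now fixed. The dryness condition requires that no edge $yv$ meeting $S$ be wet. At most $\Delta+1$ factors of the last product can vary, and each lies in $[\frac12,1]$. By (4.1) and (4.4), the variable $a=\chi_y^-$ has conditional density on $(0,\infty)$ proportional to

$$r(a)\exp\big(-\tfrac12\lambda_y(a-\beta)^2\big),\qquad 1/b\le r(a)\le1,$$

where

$$\beta=-\sum_vp_{yv}\chi_v-2\sum_{v:\,\{y,v\}\cap S\ne\emptyset}p_{yv}\chi_v^- .$$

We always have $\beta^+\le\sum_vp_{yv}\chi_v^-$. If $y\in S$, then $\beta=-\sum_vp_{yv}|\chi_v|\le0$.

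If $r$ were constant, $a$ would be a Gaussian variable of mean $\beta$ and variance at most $1$, conditioned to be positive. In that case $\mathbb E(a-\beta^+)^+\le\sqrt{2/\pi}<1$. Indeed, for $\beta\ge0$ the conditioning has probability at least $\frac12$, and for $\beta<0$ the law is dominated by the one for $\beta=0$.

The factor $r$ increases this expectation by a factor of at most $b$. So the conditional mean of $a$ is at most $\beta^++b$. Averaging gives (4.9).

*Step 2: the boundary of $D$.* Let $W=\max_Dw$ and $W'=W+h+1$. By (4.1) and (4.8), the probability of $\{\mathcal S=S\}$ given the vertex values depends only on $\chi|_D$. So the Markov property at $D$ still holds after conditioning on $\mathcal S=S$.

Let $y\in D^+\setminus D$. Given $\chi|_D$, the variable $\chi_y$ is Gaussian. Its mean is a convex combination, with deterministic coefficients, of the values on $D$ and of $\chi_\partial=-h$. Its variance is at most $1$, because $y$ has a neighbor in $D$. Thus $w(y)\le W+h+1$, and $w\le W'$ on all of $D^+$.

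*Step 3: the maximum principle.* The function $f=W'-w$ is non-negative on $D^+$. By (4.9), $f\ge W'-b$ on $S$, and

$$f(y)\ge f(v)/\Delta-b\qquad\text{whenever }y\in D\setminus S\text{ and }v\sim y.$$

Every vertex of $D$ is at most two steps from $S$, so $f\ge W'/\Delta^2-3b$ on $D$. At a point of $D$ where $w=W$ we have $f=h+1$. Therefore $W'\le\Delta^2(h+1+3b)$. Since $z\in D$, the lemma follows. ∎

### 4.5 Conclusion

By Lemmas 8 and 9, whenever $J_x>0$,

$$\mathbb E^x[L_x\mid\mathrm{Piv}_x]\le\Delta\big(5+\Delta^2(h+1+3b)\big).$$

Jensen's inequality in (4.2) gives a constant $C=C(\Delta)\ge1$ such that

$$\partial_s\Theta(h,s)\ge\frac{J}{C(1+h)}\qquad(h>0,\ 0\le s\le\tfrac12),\tag{4.10}$$

for all $o$, $n$ and $N$.

By Theorem 1, $h_*\ge h_0>0$. Fix $h\in(0,h_*)$ and put $\theta=1/(5C(2+h))$. By Lemma 7, the function $s\mapsto\Theta(h+\theta s,s)$ is Lipschitz on $[0,\frac12]$. By (4.3) and (4.10), its lower right derivative is at least

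$$J\cdot\Big(\frac1{C(2+h)}-5\theta\Big)=0,$$

where $J$ is evaluated at $(h+\theta s,s)$. So the function is non-decreasing, and

$$\Theta_{n,N}(h+\theta/2,\tfrac12)\ge\Theta_{n,N}(h,0).$$

Let $N\to\infty$, using Lemma 6, and then let $n\to\infty$. For every $o\in V$ we obtain

$$\mathbb P\big(o\leftrightarrow\infty\text{ in }\mathcal V^{(h+\theta/2)^2/2}\big)\ge\mathbb P\big(o\leftrightarrow\infty\text{ in }\{\varphi\ge h\}\big).$$

Since $h<h_*$, the right-hand side is positive for some $o$. Hence

$$u_*\ge\tfrac12(h+\theta/2)^2\ge\tfrac12h^2+\frac h{10C(2+h)} .$$

Letting $h\uparrow h_*$ proves Theorem 2, with $\kappa=h_0/(10C(2+h_0))$. ∎

## 5. Proofs of Theorem 3 and Corollary 4

*Proof of Theorem 3.* We show that every infinite path contains a set of $2^k$ points with capacity at least of order $2^k$, taken from a family of at most $e^{C2^k}$ sets.

By (1.3), $g(x,x)=1/\operatorname{cap}(\{x\})$ is bounded by a constant $g_0$. For a set $Y$ of $2^k$ vertices, define

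$$D_k(Y)=Y\cup\Big\{v:\ \sum_{y\in Y}g(y,v)>(k+1)^{-2}\Big\}.$$

If $A$ is a finite subset of the second set, then (2.1) gives

$$(k+1)^{-2}\operatorname{cap}(A)\le\sum_{y\in Y}\sum_vg(y,v)e_A(v)\le2^k.$$

By (1.3), $|D_k(Y)|\le d_k$ for a sequence satisfying $\log d_k\le C'\big(2^k(k+1)^2\big)^{1/(1+\alpha)}$. In particular,

$$\Lambda:=\sum_{k\ge0}2^{-k-1}\log(\Delta d_k)<\infty .$$

To each infinite self-avoiding path $\gamma$ we associate sets $Y_k(\gamma)\subset\gamma$ of size $2^k$. Put $Y_0(\gamma)=\{\gamma_0\}$. Given the map $Y_k$, let $\gamma'$ be the part of $\gamma$ strictly after its last visit to the finite set $D_k(Y_k(\gamma))$, and put

$$Y_{k+1}(\gamma)=Y_k(\gamma)\cup Y_k(\gamma').$$

This union is disjoint.

*Counting.* Let $n_k$ be the supremum over $x$ of the number of possible sets $Y_k(\gamma)$ with $\gamma_0=x$. The path $\gamma'$ starts at a neighbor of $D_k(Y_k(\gamma))$, so $n_{k+1}\le\Delta d_k\,n_k^2$. Since $n_0=1$, this gives $n_k\le e^{\Lambda2^k}$.

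*Capacity.* Let $a_k=\sup_\gamma\sum_{x,y\in Y_k(\gamma)}g(x,y)$. The set $Y_k(\gamma')$ avoids $D_k(Y_k(\gamma))$, so

$$a_{k+1}\le2a_k+2^{k+1}(k+1)^{-2}.$$

Hence $a_k\le(g_0+2)2^k$. By (2.3), $\operatorname{cap}(Y_k(\gamma))\ge2^k/(g_0+2)$.

A union bound now gives, for every $x$ and $k$,

$$\mathbb P(x\leftrightarrow\infty\text{ in }\mathcal V^u)\le\exp\Big(2^k\Big(\Lambda-\frac u{g_0+2}\Big)\Big).$$

Therefore $u_*\le\Lambda(g_0+2)<\infty$. ∎

*Proof of Corollary 4.* A locally finite quasi-transitive graph has bounded degree, so (1.1) holds. If it is transient, its volume growth is at least cubic, and

$$P_x(X_k=y)\le Ck^{-3/2}\qquad\text{for all }x,y\text{ and }k\ge1.$$

These are classical consequences of theorems of Gromov, Trofimov and Varopoulos; see [Wo, §§5 and 14]. For finite non-empty $A$ it follows that

$$\sum_{y\in A}g(x,y)\le1+\sum_{k\ge1}\min\big(1,\,C|A|k^{-3/2}\big)\le C'|A|^{2/3}.$$

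By (2.3), $\operatorname{cap}(A)\ge|A|^{1/3}/C'$, so (1.3) holds. Theorem 3 gives $u_*<\infty$. Theorems 1 and 2 then give $0<h_*<\sqrt{2u_*}$. ∎
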